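\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{Notation}{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{Int}

\title{Taub-NUT bubbles in the intermediate complex structure limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the Ricci-flat metrics on the $n$-dimensional Calabi-Yau hypersurfaces $\{F_0\cdots F_m+tF=0\}$, $1\le m\le n-1$, over the interior of the essential skeleton, including the walls along which the curvature concentrates. The curvature is $O(|\log|t||)$ there. Where $k+1$ chambers meet, the blow-up limit is a twisted product of a Taub-NUT type metric on $\C^{k+1}$ with a flat space. This proves a prediction of Yang Li, for all $m$ and $k$. The proof uses a priori estimates and no gluing.
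\end{abstract}

\section{Introduction}

In a polarised degeneration of $n$-dimensional Calabi-Yau (CY) manifolds, the behaviour of the Ricci-flat metrics is governed by the dimension $m$ of the essential skeleton. For $m>0$ the metrics collapse. One then wants to understand both the \emph{generic region}, which carries most of the volume, and the thin region where the curvature concentrates. The second problem is much less understood.

\begin{itemize}
\item For $m=n$, the generic region is the subject of the metric SYZ conjecture; see \cite{BL,LiSYZ}. Curvature concentration was described for K3 surfaces by Gross-Wilson \cite{GW}, and local models for threefolds were built in \cite{LiTaub}.

\item For $m=1$, Sun-Zhang \cite{SZ} constructed the CY metrics on many families by gluing, following the K3 case \cite{HSVZ}. They found an Ooguri-Vafa type neck containing a fibration by Taub-NUT metrics.

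\item For $1\le m\le n-1$, Li \cite{Li} found the $C^0$ limit of the potentials on the families below, and Li-Tosatti \cite{LT2} proved convergence of the metrics on the generic region. To our knowledge, curvature concentration has not been described for any such family with $m\ge2$.
\end{itemize}

We work in the setting of \cite{Li}. Let $M$ be a Fano manifold of dimension $n+1$ with $-K_M=(\sum_0^m d_j)L$, where $L$ is ample, $d_j>0$ and $1\le m\le n-1$. Let $F_j\in H^0(d_jL)$ and $F\in H^0(-K_M)$ have smooth, transversely intersecting zero loci. Put
\[
X_t=\{F_0\cdots F_m+tF=0\},\qquad E=\{F_0=\dots=F_m=0\},\qquad S=E\cap\{F=0\}.
\]
Let $\omega=\omega_t$ be the CY metric on $X_t$ in $2\pi c_1(L)$. The essential skeleton is the simplex $\Delta=\{y\in\R^{m+1}_{\ge0}:\sum y_j=1\}$. The limiting potential is a convex function $u$ on $\Delta$, whose gradient divides $\Delta$ into $m+1$ chambers.

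Li \cite[section 7.2.1]{Li} predicted that the metric along a wall between two chambers contains a fibration over $S$ by twisted products of Taub-NUT metrics and cylinders. He guessed that his Taub-NUT type metric on $\C^3$ appears at triple junctions, and that the pattern continues along the deeper strata. Our goal is to prove these statements.

Fix a Hermitian metric on $L$ with $|F|,|F_j|\le1$, whose curvature $\omega_M$ is K\"ahler and restricts to the CY metric $\omega_E$ on $E$. Set
\[
T=\log|t|^{-2},\qquad \epsilon=T^{-1/2},\qquad s_j=\log|F_j|^2,\qquad x_j=-s_j/T .
\]
Let $\ft=\{a\in\R^{m+1}:\sum a_j=0\}$, so that $\ft^*=\R^{m+1}/\R(1,\dots,1)$. For $y\in\Int\Delta$, let $q(y)\in\R^{m+1}$ be the representative of $-\nabla u(y)\in\ft^*$ with smallest entry zero, and put
\[
\ell(y)=1-\sum d_jq_j(y),\qquad A_y=D^2u(y),\qquad I(y)=\{j:q_j(y)=0\}.
\]
The set where $k+1$ chambers meet is $\{|I(y)|=k+1\}$. Section \ref{secOT} defines a continuous map $\Lambda:X_t\to\Delta$, which is essentially $x$ away from $\{F=0\}$. The generalised Calabi ansatz with coefficients frozen at $y$ is
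\[
\omega_{y,\nu}=\ell(y)\,\omega_M+T^{-1}\sum_{i,j\ne\nu}A_y(e_i-e_\nu,e_j-e_\nu)\,\ii\,\partial s_i\wedge\bar\partial s_j,\qquad 0\le\nu\le m .
\]
Near $E$, the hypersurface is locally $\{z_0\cdots z_m=tf(w)\}$, so the torus with Lie algebra $\ft$ acts locally. Its stabilisers are nontrivial where two of the divisors $D_j=X_t\cap\{F_j=0\}$ meet. With distances measured by $\omega$, put $\varrho_\nu=\min_{j\ne\nu}\dist(\cdot,D_j)$. Then $\varrho=\max_\nu\varrho_\nu$ is the distance to the second nearest divisor.

\begin{thm}\label{thmA}
Let $K\subset\Int\Delta$ be compact. There are $C,c>0$ such that, for small $t$, the following hold at every $p\in X_t$ with $y=\Lambda(p)\in K$.
\begin{enumerate}
\item $|\mathrm{Rm}|\le C(\epsilon+\min(\varrho,1))^{-2}$, and the injectivity radius is at least $c\epsilon$.
\item If $\varrho_\nu\ge C\epsilon$, then $|\omega-\omega_{y,\nu}|_\omega\le C\epsilon/\varrho_\nu+o(1)$, where $o(1)\to0$ uniformly as $t\to0$.
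\item The Lie derivative of $\omega$ along the generators of the local torus actions has norm at most $|t|^c$.
\end{enumerate}
\end{thm}

To describe the region $\varrho\lesssim\epsilon$, we need the model metrics. On $\C^{k+1}$ put $w=z_0\cdots z_k$, and consider the $k$-dimensional diagonal torus preserving $w$. For an inner product $A$ on its Lie algebra, let $A_{ij}=A(e_i-e_0,e_j-e_0)$ and
\[
\omega_A=\ii\,dw\wedge d\bar w+\sum_{i,j=1}^kA_{ij}\,\ii\,d\log z_i\wedge d\log\bar z_j\qquad\text{on }\{w\ne0\}.
\]

\begin{defn}\label{defTN}
A complete torus invariant K\"ahler metric $\omega$ on $\C^{k+1}$ is of \emph{Taub-NUT type with parameter $A$} if
\begin{itemize}
\item $\omega^{k+1}=\omega_A^{k+1}$, so that $\omega$ is Ricci-flat;
\item the generators of the torus are bounded, and $\log|z_j|\le C(1+\dist(0,\cdot))$;
\item $|\omega-\omega_A|_{\omega_A}\le C|w|^{-\gamma}$ on $\{|w|\ge C\}$, for some $0<\gamma<1$.
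\end{itemize}
\end{defn}

Such a metric is unique up to the complexified torus action (Theorem \ref{thmU}), and we denote it by $\omega_A^{TN}$. For $k=0$ it is flat $\C$, and for $k=1$ it is the Taub-NUT metric \cite{LeBrun}. For $k=2$ it is Li's metric on $\C^3$, whose construction \cite[Chapter 2]{LiTaub} gives these properties. Our proofs do not use these identifications.

Now let $A$ be an inner product on $\ft$, let $\emptyset\ne I\subset\{0,\dots,m\}$, and let $\ft_I\subset\ft$ consist of the vectors supported in $I$. For $j\notin I$, let $a^j\in\ft$ be the vector $A$-orthogonal to $\ft_I$ with $a^j_l=\delta_{jl}$ for $l\notin I$. On $Z_I=\C^I\times(\C^*)^{I^c}\times\C^{n-m-1}$ define the \emph{twisted product}
\begin{equation}\label{twisted}
\omega_{I,A}=\Pi^*\omega^{TN}_{A|_{\ft_I}}+\sum_{i,j\notin I}A(a^i,a^j)\,\ii\,d\log z_i\wedge d\log\bar z_j+\omega_{\mathrm{Eucl}},
\end{equation}
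where $\Pi=(z_i\prod_{j\notin I}z_j^{-a_i^j})_{i\in I}$. The map $\Pi$ is multivalued, but its branches differ by the torus action.

\begin{thm}\label{thmB}
Let $t\to0$ along a sequence, and let $p_t\in X_t$ satisfy $\Lambda(p_t)\to y\in\Int\Delta$. Along a subsequence, the pointed K\"ahler manifolds $(X_t,T\omega_t,p_t)$ converge smoothly to $(Z_I,\omega_{I,A_y})$ for some $I$.
\begin{enumerate}
\item If $\varrho(p_t)/\epsilon\to\infty$, then $|I|=1$ and the limit is flat.
\item If $\varrho(p_t)/\epsilon$ is bounded, then $I=\{j:\dist(p_t,D_j)=O(\epsilon)\}$. We have $I\subset I(y)$ and $|I|\ge2$, and the limit is not flat.
\item If $|I(y)|\ge2$, then every point of $S$ is the limit in $M$ of such a sequence $p_t$ with $I=I(y)$.
\end{enumerate}
\end{thm}

The existence of the metrics $\omega^{TN}$ occurring here is part of the assertion. In particular, the bound $|\mathrm{Rm}|\le C|\log|t||$ is sharp whenever $K$ meets a wall. Neither theorem treats the boundary of $\Delta$.

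The metric has three length scales: $\epsilon^{-1}$ for the skeleton, $1$ for $E$, and $\epsilon$ for the torus. We pass between them using harmonic function theory, whose constants on a Ricci-flat manifold are insensitive to collapsing. The main new device handles the zeros of the coordinates $z_j$. We compare $\log|z_j|^2$ with its least harmonic majorants on dyadic balls. Since $z_0\cdots z_m$ is a multiple of a coordinate function, consecutive majorants differ by a bounded positive harmonic function, and the resulting gradient errors are summable.

Several ingredients have well known sources. Fibrewise averages and extrema of the potential appear in \cite{Li,LT2}. Sharp gradient bounds from the mean value inequality are familiar from the theory of splitting functions, for example \cite{CCM}. Our uniqueness proof follows the improvement of flatness strategy of Sz\'ekelyhidi \cite{Sz}.

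Section \ref{secBG} collects the analytic tools, and section \ref{secOT} discusses the limiting potential. Sections \ref{secMacro}, \ref{secUnit} and \ref{secMicro} treat the three scales in turn and prove Theorem \ref{thmA}. Section \ref{secTN} proves the uniqueness theorem and Theorem \ref{thmB}. Section \ref{secFurther} lists what remains open.

\begin{Notation}
We write $\Box=\tr_\omega\ddb$, and $\avg_B$ for the mean over $B$. The normalised CY measure is $\mu_t$. Constants $C,c>0$ are independent of $t$ and may change from line to line. \emph{Exponentially small} means $O(e^{-cT})$. Estimates at $p\in X_t$ are asserted uniformly for $\Lambda(p)$ in any compact $K\subset\Int\Delta$. We may therefore use earlier estimates on a larger $K$, and it suffices to argue along sequences with $\Lambda(p)\to y_*\in\Int\Delta$.
\end{Notation}

\section{Some background on Ricci-flat geometry}\label{secBG}

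On a complete Ricci-flat K\"ahler manifold, the following hold for $B=B(p,r)$, with constants depending only on the dimension \cite{CY,SC,Jiang}.

\begin{itemize}
\item[(R1)] The Bishop-Gromov volume comparison.
\item[(R2)] If $|\Box v|\le\lambda$ on $2B$, then $\sup_B|\nabla v|\le C(r^{-1}\sup_{2B}|v|+r\lambda)$. If $v\ge0$ is harmonic on $2B$, then $\sup_B(v+r|\nabla v|)\le C\inf_Bv$.
\item[(R3)] If $\Box v\ge-\lambda$ on $2B$, then $\sup_Bv_+\le C(\avg_{2B}v_++\lambda r^2)$.
\item[(R4)] If $v\ge0$ and $\Box v\le\lambda$ on $2B$, then $\avg_Bv\le C(\inf_Bv+\lambda r^2)$.
\item[(R5)] If $\eta$ is a holomorphic vector field, or $\eta=\partial v$ with $v$ a complex valued harmonic function, then $|\eta|^2$ is subharmonic. If $|\eta|$ is constant, then $\eta$ is parallel.
\end{itemize}

We also use the interior Calabi estimates (see \cite{SW}). A Ricci-flat K\"ahler metric which is uniformly equivalent to the Euclidean metric on the unit ball of $\C^n$ has uniform $C^\infty$ bounds on the half ball.

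\begin{lem}\label{thin}
Let $f$ be holomorphic on $2B$, with $|\nabla f|\le C_0$ and $\sup_B|f|\ge c_0r$. For $0<\eta<1/2$, the set $\{|f|\le\eta r\}$ occupies at most a fraction $C/|\log\eta|$ of $B$. Every ball of radius $r/10$ inside $B$ contains a point with $|f|\ge cr$. Here $C,c$ depend only on $C_0,c_0$ and the dimension.
\end{lem}

\begin{proof}
The function $\log(\sup_{2B}|f|/|f|)$ is nonnegative and superharmonic on $2B$, and its infimum over $B$ is bounded. By (R4) its mean over $B$ is bounded. This gives the first claim, and (R1) then gives the second.
\end{proof}

\begin{lem}\label{amgm}
Let $\omega,\omega'$ be positive $(1,1)$-forms with $|\log(\omega^n/\omega'^n)|\le\delta\le1$ and $\avg\tr_{\omega'}\omega\le n+\delta$. Then $\avg|\omega-\omega'|_{\omega'}\le C\sqrt\delta$.
\end{lem}

\begin{proof}
For each relative eigenvalue $\lambda$, the nonnegative quantity $g=\lambda-1-\log\lambda$ has mean at most $2\delta$, and $|\lambda-1|\le C(\sqrt g+g)$.
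\end{proof}

\section{Optimal transport and the limiting potential}\label{secOT}

\subsection{Regularity of the solution}

Write $\ell(q)=1-\sum d_jq_j$. We identify $Q=\{q\in\R^{m+1}:\min q_j=0,\ \ell(q)\ge0\}$ with its image in $\ft^*$. This image is a simplex, on which $\ell$ is concave and piecewise linear. The function $u$ of \cite[section 4]{Li} is the convex function on $\Delta$ for which $-\nabla u$ pushes Lebesgue measure forward to a multiple of $\ell^{n-m}dq$.

\begin{lem}\label{ureg}
The map $y\mapsto q(y)$ is a homeomorphism $\Delta\to Q$. On $\Int\Delta$ the function $u$ is $C^2$, the Hessian $A_y$ is positive definite, and $\ell(y)^{n-m}\det A_y$ is constant.
\end{lem}

\begin{proof}
A measure is called doubling if every ellipsoid centred in its support has mass at most a fixed multiple of the mass of the concentric half ellipsoid. Jhaveri-Savin \cite[Theorem 1.1]{JS} prove that the optimal map between doubling densities on bounded convex domains is H\"older continuous up to the boundary. Our target measure is doubling, since $\ell((q+q')/2)\ge\ell(q)/2$ for $q,q'\in Q$.

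Applying their theorem in both directions gives the homeomorphism. So $u$ is strictly convex, and in the interior it is an Alexandrov solution with positive H\"older Monge-Amp\`ere density. Caffarelli's interior $C^{2,\alpha}$ estimate \cite{Caf} finishes the proof.
\end{proof}

In particular the walls are $C^1$ submanifolds and have measure zero.

\subsection{The map to the skeleton}

For $x\in[0,\infty]^{m+1}$ with $\sum x_j\ge1$, and with the convention $0\cdot\infty=0$, define
\[
L_y(x)=u(y)+\langle q(y),y-x\rangle,\qquad U(x)=\max_{y\in\Delta}L_y(x).
\]
Then $U$ is the extension of $u$ used in \cite[section 4.4]{Li}. It is convex and nonincreasing in each variable. Let $\Lambda(x)$ be the unique minimiser of $u$ on the polytope $\{y\in\Delta:y_j\le x_j\ \forall j\}$. This depends continuously on $x$.

\begin{lem}\label{Lambda}
Let $y\in K$.
\begin{enumerate}
\item $\Lambda(x)=y$ if and only if $x\ge y$ and $q_j(y)(x_j-y_j)=0$ for all $j$. In this case $U(x)=L_y(x)=u(y)$.
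\item $U(x)-L_y(x)\ge c|\Lambda(x)-y|^2$ for all $x$.
\item If $q_0(y)=0$, and $\tilde x\in\Delta$ has $\tilde x_j=x_j$ for $j\ge1$, then $|\Lambda(x)-y|\le C|\tilde x-y|$.
\end{enumerate}
\end{lem}

\begin{proof}
Item 1 is the first order condition for the minimum, together with $U(x)\le U(y)$.

For item 2, suppose first that $\hat y=\Lambda(x)$ is interior. Then $U(x)-L_y(x)\ge u(\hat y)-L_y(\hat y)\ge c|\hat y-y|^2$. In general we may assume $x$ is finite. The convex function $U-L_y$ is nondecreasing along the segment from $y$ to $x$. So we can apply the interior case at the first point of the segment where $|\Lambda-y|$ reaches a fixed small value.

Item 3 follows from item 2 and $U(x)-L_y(x)\le u(\tilde x)-L_y(\tilde x)$.
\end{proof}

On $X_t$ we have $\sum s_j=-T+\log|F|^2$. So composing with $x$ defines $\Lambda:X_t\to\Delta$, and
\begin{equation}\label{xLambda}
\sum_j|x_j-\Lambda_j|=-T^{-1}\log|F|^2 .
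\end{equation}
Write $\omega=\omega_M+\ddb\varphi$. We rely on two results about these metrics.

\begin{thm}\label{input}
For a suitable additive normalisation, $\sup_{X_t}|\varphi/T-U(x)|\to0$ \textup{\cite[Proposition 6.13]{Li}}. Moreover $\operatorname{diam}(X_t,\omega)\le C/\epsilon$ \textup{\cite{LT1}}.
\end{thm}

In particular $|\varphi|\le CT$, and (R1) gives
\begin{equation}\label{crudevol}
\mu_t(B(p,r))\ge c(\epsilon r)^{2n},\qquad r\le1/\epsilon .
\end{equation}

\subsection{Adapted charts}

Near a point of $E$, choose a frame of $L$, with squared norm $e^{-\phi}$, and let $z_j$ and $f$ represent $F_j$ and $-F$. We can complete the $z_j$ to coordinates $(z,w_1,\dots,w_{n-m})$ on $M$ so that $f=1$ (away from $S$) or $f=w_1$ (near $S$). Then
\[
X_t=\{z_0\cdots z_m=tf\}.
\]
We fix finitely many such polydisc charts, with smaller polydiscs still covering $E$. Estimates in a chart are understood on fixed compact subsets. For $a\in\ft\otimes\C$, the field $\xi_a=\sum a_jz_j\partial_{z_j}$ is tangent to $X_t$. On $\Lambda^{-1}(K)$ all the $z_j$ are exponentially small.

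The holomorphic volume form of $X_t$ is
\[
g(z,w)\,dw_1\wedge\dots\wedge dw_{n-m}\wedge d\log z_1\wedge\dots\wedge d\log z_m .
\]
Here $g$ is a unit independent of $t$, and $g(0,w)\,dw$ is the holomorphic volume form of $E$. The total volume of this form is comparable to $T^m$. It follows that $\Lambda^{-1}(K)\cap\{|F|\le e^{-cT}\}$ has exponentially small measure, and that $\Lambda_*\mu_t$ converges to normalised Lebesgue measure.

On $\Lambda^{-1}(K)$ we have, for every $y\in\Int\Delta$ and every $\nu$,
\begin{equation}\label{volform}
\omega^n=(1+o(1))\Big(\ell(y)\omega_E+T^{-1}\sum_{i,j\ne\nu}A_y(e_i-e_\nu,e_j-e_\nu)\,\ii\,d\log z_i\wedge d\log\bar z_j\Big)^n .
\end{equation}
This is the computation of \cite[Proposition 5.6]{Li}. Indeed, by Lemma \ref{ureg} the top power on the right is independent of $y$, and is a constant multiple of the volume form obtained by replacing $g$ with $g(0,w)$. The constants match because its total mass over $\Delta$ is
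\[
(2\pi)^m\frac{n!}{(n-m)!}\int_Q\ell^{n-m}dq\int_E\omega_E^{n-m}=(2\pi)^n\Big(\sum d_j\Big)(L^{n+1})=\int_{X_t}\omega^n .
\]

\section{Estimates at the scale of the skeleton}\label{secMacro}

The aim of this section is a sharp pointwise upper bound for the torus generators, valid also on the walls.

\subsection{Crude bounds}

Put $\tau=\tr_\omega\omega_M$.

\begin{lem}\label{chernlu}
Let $q\ge0$ with $\ell(q)\ge c$, and let $\rho=\varphi-\langle q,s\rangle+\mathrm{const}$. Then, on all of $X_t$,
\[
\Box\rho\le n-\ell(q)\tau,\qquad \log\tau\le C(1+\rho-\min\rho).
\]
\end{lem}

\begin{proof}
The first inequality follows from $\ddb s_j\ge-d_j\omega_M$. The Chern-Lu inequality gives $\Box\log\tau\ge-C_1\tau$. At a maximum of $\log\tau-\ell(q)^{-1}(C_1+1)\rho$ we therefore have $\tau\le C$, and the second inequality follows.
\end{proof}

For $y\in K$ put $\rho_y=\varphi-TL_y(x)$. By Theorem \ref{input} and Lemma \ref{Lambda},
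\begin{equation}\label{rho}
\rho_y\ge cT|\Lambda-y|^2-o(T)\ \text{ on }X_t,\qquad \rho_y=o(T)\ \text{ on }\Lambda^{-1}(y).
\end{equation}
Hence $\tau\le e^{o(T)}$ on $\Lambda^{-1}(K)$.

\begin{lem}\label{lip}
If $\Lambda(p)\in K$, then $|\Lambda(p')-\Lambda(p)|\le C\epsilon\dist(p,p')+o(1)$ for all $p'\in X_t$.
\end{lem}

\begin{proof}
By stopping a minimising geodesic when $\Lambda$ leaves a compact neighbourhood of $K$, we may assume that $\hat y=\Lambda(p')$ lies in that neighbourhood. Let $y=\Lambda(p)$ and $r=1+\dist(p,p')$. Apply (R4) to $\rho_y-\min\rho_y$ on $B(p,2r)$, and to $\rho_{\hat y}-\min\rho_{\hat y}$ on $B(p',r)$. By (R1), there is a point of $B(p',r)$ where both functions are at most $Cr^2+o(T)$. Now use \eqref{rho} at this point.
\end{proof}

The fields $\xi_a$ depend on the chart. The next lemma shows that this causes no trouble.

\begin{lem}\label{glue}
Let $|a|\le1$. On $\Lambda^{-1}(K)$ we have $|\xi_a|_\omega\le e^{o(T)}$, and the fields $\xi_a$ of two charts differ by an exponentially small amount. There is a Lipschitz function $G_a$ with $|G_a-|\xi_a|^2|\le e^{-cT}$ in each chart and $\Box G_a\ge-e^{-cT}$.
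\end{lem}

\begin{proof}
In a chart, the holomorphic vector fields annihilating $z_0\cdots z_m/f$ form a free module. A basis consists of $m$ of the fields $\xi_a$ and the fields $\partial_{w_b}$, except that $\partial_{w_1}$ is replaced by $w_1\partial_{w_1}+z_0\partial_{z_0}$ when $f=w_1$.

Let $\eta$ be a basis field. Its divergence with respect to the holomorphic volume form of $X_t$ is the restriction of a fixed holomorphic function. Also $|\eta|_\omega^2=|\eta|^2_{\omega_M}+\eta\bar\eta\varphi$. Integrating by parts twice against a fixed cutoff $\chi$ on the chart gives $\int\chi|\eta|^2d\mu_t\le CT$.

Since $\tau\le e^{o(T)}$ on $B(p,1)$, a ball about $p$ of radius $e^{-o(T)}$ stays in $\{\chi=1\}$. Then (R3), (R5) and \eqref{crudevol} give $|\eta|(p)\le e^{o(T)}$. The difference of the fields $\xi_a$ of two charts has coefficients $O(|z|)$ in this basis, so it is exponentially small.

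Finally, for each chart choose a fixed smooth function $\chi$, equal to $0$ on the smaller polydisc and to $1$ near the boundary. Let $G_a$ be the maximum over the charts of $|\xi_a|^2-e^{-c'T}\chi$, with $c'$ small. No term attains the maximum near the boundary of its own chart. Since $|\Box\chi|\le C\tau$, the claim follows from (R5).
\end{proof}

\subsection{Averages over cells}\label{secCells}

Fix $y_*\in\Int\Delta$, possibly on a wall, and relabel so that $q_0(y_*)=0$. Write $A=A_{y_*}$ and $\omega_*=\omega_{y_*,0}$. A prime on $x,y,s,Y$ denotes omission of the zeroth entry. For small $\delta_0>0$ let
\[
\cN=\{|x'-y_*'|\le\delta_0\}\subset X_t .
\]
We allow $\delta_0$ to shrink finitely many times. By Lemma \ref{Lambda}, $|\Lambda-y_*|\le C|x'-y_*'|$ on $\cN$. Conversely, by \eqref{xLambda}, the part of $\{|\Lambda-y_*|\le\delta_0/2\}$ outside $\cN$ has exponentially small measure.

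On $\cN$ we use the coordinates $w$ and $\zeta_j=\log z_j$, $1\le j\le m$, so that $\xi_j:=\xi_{e_j-e_0}=\partial/\partial\zeta_j$. All of $z_0,\dots,z_m$ are exponentially small, together with their derivatives in these coordinates. Up to such errors, $\omega_M=\omega_E$, $s_j=2\operatorname{Re}\zeta_j-d_j\phi(0,w)$, and $\mu_t$ is a constant multiple of
\[
dV=\omega_M^{n-m}\wedge\beta,\qquad \beta=\bigwedge_{j=1}^m\ii\,\partial s_j\wedge\bar\partial s_j .
\]
Thus $\cN$ is modelled on an open subset of a $(\C^*)^m$-bundle over $E$.

For $y\in\Delta$ near $y_*$ put $Y=-Ty$, and call $\{|s'-Y'|\le1\}$ the \emph{cell} at $Y$. The cells are connected, and have uniformly bounded geometry for the metric $\omega_M+\sum_1^m\ii\,\partial s_j\wedge\bar\partial s_j$.

Fix a smooth function $\chi\ge0$ on $\R^m$, positive exactly on the open unit ball. Define $\langle v\rangle_Y=\int v\,\chi(s'-Y')\,dV$, with $\chi$ normalised so that $\langle1\rangle_Y=1+O(e^{-cT})$. For $v\ge0$, a bound on these averages gives a bound on the means over cells, by covering. Put
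\[
\Phi(Y)=\langle\varphi\rangle_Y,\qquad G_{ij}=\langle\xi_i,\xi_j\rangle_\omega,\qquad H=\omega\wedge\omega_M^{n-m-1}\wedge\beta\,/\,dV .
\]
Chart dependent quantities are patched with a fixed partition of unity on $M$. Subscripts on $\Phi$ denote derivatives along $e_j-e_0$.

\begin{lem}\label{identities}
Up to exponentially small errors,
\[
\Phi_{ij}=\langle G_{ij}\rangle_Y,\qquad \langle H\rangle_Y=1-\sum_1^md_j\Phi_j .
\]
For Lipschitz $v$, we have $\partial_j\langle v\rangle_Y=\langle\xi_jv\rangle_Y+O(e^{-cT}\sup|v|)$.
\end{lem}

\begin{proof}
Up to exponentially small errors, $\xi_j$ preserves $dV$, annihilates the partition of unity, and satisfies $\xi_js_i=\delta_{ij}$. Also $G_{ij}=\xi_i\bar\xi_j\varphi$ up to such an error. Integration by parts gives the first and last formulae.

On $\cN$ we have $\ddb s_j=-d_j\omega_M$ for $j\ge1$. Hence
\[
\ddb(\chi\beta)\wedge\omega_M^{n-m-1}=\sum d_j\chi_j\,dV
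\]
modulo terms containing $\omega_M^{n-m+1}$, which are exponentially small. Stokes' theorem gives the formula for $H$.
\end{proof}

So $\Phi$ is convex up to an exponentially small error. By Theorem \ref{input}, \eqref{xLambda} and the integrability of $\log|F|$ on $E$, we have $T^{-1}\Phi(-Ty)\to u(y)$ uniformly. Convexity then implies that
\begin{equation}\label{Phiconv}
\Phi_j=q_j(y)-q_0(y)+o(1),\qquad T\Phi_{ij}\rightharpoonup u_{ij}\ \text{ as measures in }y .
\end{equation}
Splitting the tangent space into $\ker\partial s'$ and the span of the $\xi_j$, we find
\begin{equation}\label{trace}
\tr_{\omega_{y,0}}\omega=(1+O(e^{-cT}))\Big(\frac{n-m}{\ell(y)}H+T\sum u^{ij}(y)G_{ij}\Big),
\end{equation}
where $(u^{ij})$ is the inverse of $(u_{ij})$. By Lemma \ref{identities} and \eqref{Phiconv},
\begin{equation}\label{Havg}
\langle H\rangle_Y=\ell(y)+q_0(y)\sum_0^md_j+o(1).
\end{equation}

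\subsection{Length of the torus orbits}

\begin{prop}\label{orbits}
For $a\in\ft\otimes\C$ with $|a|\le1$, we have $T|\xi_a|^2(p)\le A_{\Lambda(p)}(a,\bar a)+o(1)$.
\end{prop}

\begin{proof}
Let $\Lambda(p)\to y_*$. By \eqref{Phiconv}, $\int_\cN TG_{jj}\,d\mu_t\le C$. For small fixed $\delta$, the ball $B(p,\delta/\epsilon)$ has measure at least $c(\delta)$. By Lemma \ref{lip}, it lies in $\cN$ up to a set of exponentially small measure. Applying (R3) to $G_a$ gives $T|\xi_a|^2\le C$.

Next we show that $T|\xi_a|^2-A_\Lambda(a,\bar a)\to0$ in measure on $\Lambda^{-1}(K)$. The walls have measure zero, so it suffices to work near an interior point of a chamber. We may assume that $q_0=0$ there. By \eqref{Phiconv}, \eqref{trace} and \eqref{Havg}, the function $y\mapsto\langle\tr_{\omega_{y,0}}\omega\rangle_Y$ converges weakly to $n$. Then \eqref{volform} and Lemma \ref{amgm} show that $|\omega-\omega_{y,0}|$, averaged first over cells and then over $y$, tends to zero. This proves the convergence in measure.

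Finally, let $\lambda_\delta$ be the supremum of $A_\Lambda(a,\bar a)$ on $B(p,\delta/\epsilon)$. The function $(TG_a-\lambda_\delta)_+$ is bounded on this ball and tends to zero in measure. By (R3), $TG_a(p)\le\lambda_\delta+o(1)$. Now let $\delta\to0$, using Lemma \ref{lip}.
\end{proof}

This upper bound forces the metric to be close to the ansatz on \emph{every} cell.

\begin{prop}\label{cells}
Given $\eta>0$, there is $\delta>0$ such that $\langle|\omega-\omega_*|_{\omega_*}\rangle_Y\le\eta$ whenever $|y-y_*|\le\delta$ and $t$ is small. In particular, after shrinking $\delta_0$,
\begin{equation}\label{unifconvex}
\tfrac12A\le T\,D^2\Phi\le2A,\qquad \langle\tr_{\omega_*}\omega\rangle_Y\le C .
\end{equation}
\end{prop}

\begin{proof}
Use \eqref{trace} for $\omega_*$. Proposition \ref{orbits} bounds the vertical term, and \eqref{Havg} bounds the horizontal term. So $\langle\tr_{\omega_*}\omega\rangle_Y$ exceeds $n$ by an amount which is arbitrarily small for small $\delta$ and $t$. Apply Lemma \ref{amgm}, and then Lemma \ref{identities}.
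\end{proof}

\section{Estimates at the scale of $E$}\label{secUnit}

We now prove $\omega\ge c\,\omega_M$. By Lemma \ref{chernlu}, it is enough to replace the errors $o(T)$ in \eqref{rho} by bounded errors. We do this by using $\Phi$ in place of $u$. The notation of section \ref{secCells} remains in force.

\subsection{Oscillation of the potential}

\begin{lem}\label{skoda}
There is $\alpha>0$ such that $e^{-\alpha(\varphi-\Phi(Y))}$ has bounded mean on the cell at $Y$. Moreover $\varphi\le\Phi(Y)+C$ on $\{s_j\le Y_j,\ 0\le j\le m\}$.
\end{lem}

\begin{proof}
Fix $w$ in a chart and regard $\varphi$ as a function of $\zeta$. On a ball of radius $cT$ it is $O(T)$, and its Euclidean Laplacian is $O(1/T)$ by Proposition \ref{orbits}. Hence its gradient in $\zeta$ is bounded.

Let $\varphi_Y$ be the supremum of $\varphi$ on the cell. By the gradient bound, $\varphi\le\varphi_Y+C(1+|s'-Y'|)$ on $\cN$. So $\varphi-\varphi_Y$ is $\omega_M$-plurisubharmonic, is bounded above on an enlarged cell, and vanishes somewhere on the cell. Cover the cell by boundedly many coordinate balls in $(w,\zeta)$. Compactness of plurisubharmonic functions and the local Skoda estimate \cite[section 4.4]{Hor} bound the mean of $e^{-\alpha(\varphi-\varphi_Y)}$. In particular $|\varphi_Y-\Phi(Y)|\le C$, which gives the first claim.

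Suppose $s\le Y$ at some point. If $|F|\ge c$ there, then $|s-Y|\le C$ and we are done. Otherwise the point lies in a chart with $f=w_1$, where $(z_0,\dots,z_m,w_2,\dots,w_{n-m})$ are coordinates on $X_t$. Choose radii with
\[
|z_j|\le r_j\le Ce^{Y_j/2},\qquad \prod r_j=c_0|t|,
\]
where $c_0$ is small and fixed. The polydisc in $z$ with these radii lies in the chart. On its distinguished boundary $|s-Y|\le C$. The maximum principle for the plurisubharmonic function $\phi+\varphi$ finishes the proof.
\end{proof}

\subsection{Lower bound on the metric}

Put $\vol=\epsilon^{-m}\mu_t$. For a given $Y$, let $\theta=\epsilon(s'-Y')$. On $\cN$, the measure $\vol$ is comparable to $d\theta$ times a probability measure on the fibres of $\theta$.

\begin{prop}\label{unit}
Let $\Lambda(p)\to y_*$. Then $\tau(p)\le C$ and $\vol B(p,1)\ge c$. There is $Y$ with $-Y/T\to y_*$ such that $B=B(p,2)$ satisfies
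\begin{equation}\label{tight}
\int_{B\cap\cN}|\theta|^2\,d\vol\le C\vol B,\qquad \vol(B\setminus\cN)\le e^{-cT}.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: a supporting function.} Let $Y$ minimise $\Phi$ subject to $Y\ge s(p)$ and $|y'-y_*'|\le\delta_0$. Since $\Phi/T\to u$, we have $y\to y_*$, so the second constraint is inactive. Let $q$ represent $\nabla\Phi(Y)\in\ft^*$, with $\min q_j=0$. The first order condition gives $q_j(Y_j-s_j(p))=0$. Define
\[
\psi=\varphi-\Phi(Y)-\langle q,s-Y\rangle .
\]
Then $\psi(p)\le C$ by Lemma \ref{skoda}, and $\Box\psi\le n$.

By \eqref{Phiconv} and Lemma \ref{ureg}, $q=q(\hat y)$ with $\hat y\to y_*$. Hence $\psi=\rho_{\hat y}+o(T)$. By \eqref{rho}, for small $c_1$ the set $\{\psi\le c_1T\}\setminus\cN$ has exponentially small volume.

On $\cN$ we have
\[
\langle q,s-Y\rangle=\sum_1^m\Phi_j(Y)(s_j-Y_j)+q_0\log|F|^2,
\]
and the last term is nonpositive. So \eqref{unifconvex} and Lemma \ref{skoda} give
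\begin{equation}\label{gauss}
\int_\cN e^{-\alpha\psi+c|\theta|^2}\,d\vol\le C .
\end{equation}

\emph{Step 2: volume of balls.} We claim that if $\psi(p_0)\le\min\psi+C_0$, then $\vol B(p_0,1)\ge c(C_0)$.

Let $v=\dist(p_0,\cdot)$, and write $\bar v(\theta)$ for its average $\langle v\rangle$ over the cell centred at $\theta$. Put $D=1+\bar v(0)$, so that $D\le C/\epsilon$. By \eqref{unifconvex} and the Poincar\'e inequality, $|v-\bar v|$ has bounded mean on each cell. By Lemma \ref{identities} and Proposition \ref{orbits}, $\bar v$ is uniformly Lipschitz in $\theta$. Thus $B(p_0,CD)$ contains at least half of each cell with $|\theta|\le cD$, and $\vol B(p_0,CD)\ge cD^m$. By (R1), it suffices to show that $D$ is bounded.

Let $r=\kappa D$, where $\kappa$ is a small constant, and suppose that $D$ is large. By (R1), $\vol B(p_0,r)\ge c\kappa^{2n}D^m$. By (R4), at least half of this ball satisfies $\psi\le Cr^2$, with $C$ independent of $\kappa$. We divide this half into three parts.
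\begin{itemize}
\item The part outside $\cN$ has exponentially small volume, since $Cr^2\le c_1T$ for small $\kappa$.
\item By \eqref{gauss}, the part with $|\theta|\ge C_1r$ has volume at most $Ce^{-r^2}$, for a large $C_1$ independent of $\kappa$.
\item On $\{|\theta|\le C_1r\}$ we have $\bar v\ge D/2$ for small $\kappa$. So $\{v\le r\}$ occupies at most a fraction $C/D$ of each such cell.
\end{itemize}
Fixing $\kappa$, we obtain
\[
c\kappa^{2n}D^m\le e^{-cT}+Ce^{-\kappa^2D^2}+CD^{m-1}.
\]
This bounds $D$ and proves the claim.

\emph{Step 3: conclusion.} Apply Step 2 at a minimum point $p_0$ of $\psi$. By (R4), we have $\psi\le\min\psi+C$ on half of $B(p_0,1)$. Then \eqref{gauss} gives $\min\psi\ge-C$. So $\psi(p)\le\min\psi+C$. Lemma \ref{chernlu} now gives $\tau(p)\le C$, and Step 2 gives $\vol B(p,1)\ge c$.

By (R4), $\avg_B\psi_+\le C$. The first bound in \eqref{tight} follows from \eqref{gauss} and the elementary inequality $|\theta|^2\le C\psi_++Ce^{-\alpha\psi+c|\theta|^2}$. The second follows from Lemma \ref{lip}.
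\end{proof}

\section{Estimates at the scale of the torus}\label{secMicro}

Let $\Lambda(p)\to y_*$. Since $\tau\le C$, there is a fixed $0<r_0<1/4$ such that $B_\omega(p,4r_0)$ lies in one adapted chart. We now rescale:
\[
\hat\omega=T\omega,\qquad R=r_0/\epsilon,\qquad \hat w=w/\epsilon,\qquad \hat f=f/\epsilon,\qquad \hat\varrho_\nu=\varrho_\nu/\epsilon .
\]
Unless stated otherwise, norms and balls $B(r)=B(p,r)$ in this section refer to $\hat\omega$. We have $|\nabla\hat w|\le C$ on $B(4R)$. By \eqref{volform},
\begin{equation}\label{pinch}
c\le|d\hat w_1\wedge\dots\wedge d\hat w_{n-m}\wedge d\log z_1\wedge\dots\wedge d\log z_m|\le C .
\end{equation}

\subsection{Harmonic majorants}

The functions $\sigma_j=\log|z_j|^2$ are subharmonic, and $\sum\sigma_j=\log|t\epsilon\hat f|^2$. For $r\le R$, let $h_j^r$ be the least harmonic majorant of $\sigma_j$ on $B(r)$, and put $\cM(r)=\sup_{B(r)}|\hat f|$. Least harmonic majorants are additive. Hence, on $B(r)$,
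\begin{equation}\label{majorant}
0\le h^r_j-\sigma_j\le\sum_i(h_i^r-\sigma_i)\le2\log\big(\cM(r)/|\hat f|\big).
\end{equation}

For $b\in\C^{m+1}$ and $b'\in\C^{n-m}$, put
\[
\|(b,b')\|^2=A^{-1}(b,\bar b)+\Big|\sum b'_ldw_l\Big|^2_{\ell(y_*)\omega_E},
\]
where $b$ is regarded as an element of $\ft^*\otimes\C$. This is a function of $w$.

\begin{lem}\label{top}
We have $\cM(R/64)\ge cR$, and $|\nabla h_j^R|\le C$ on $B(R/2)$. On $B(R/4)$, for $|b|+|b'|\le1$,
\[
\Big|\sum b_j\partial h_j^R+\sum b_l'd\hat w_l\Big|^2\le\|(b,b')\|^2+o(1).
\]
\end{lem}

\begin{proof}
Take $Y$ from Proposition \ref{unit}. On $\cN$ we have $(s_j-Y_j)_+\le C|\theta|/\epsilon$ for all $0\le j\le m$, and everywhere $s_j-Y_j\le T$. For the unscaled metric, $\Box s_j\ge-C$ on $B_\omega(p,2)$. So \eqref{tight} and (R3) give $\sigma_j\le Y_j+CR$ on $B(R)$.

Fix $\eta>0$. We use \eqref{tight}, the lower bound on $\vol B_\omega(p,1)$, (R1) and Proposition \ref{cells}. For small $t$, they show that outside a fraction $\eta$ of $B(R)$ the point lies in $\cN$ and
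\begin{equation}\label{good}
|\theta|\le C(\eta),\qquad |f|\ge c(\eta),\qquad |\omega-\omega_*|_{\omega_*}\le\eta .
\end{equation}
For a small fixed $\eta$, some point of $B(R/64)$ satisfies \eqref{good}. This gives $\cM(R/64)\ge cR$. At the same point $h_j^R\ge\sigma_j\ge Y_j-CR$. Applying (R2) to the positive harmonic function $Y_j+CR-h_j^R$ gives the gradient bound.

Now let $\eta$ be arbitrary, and consider a point of $B(R/2)$ satisfying \eqref{good}. By \eqref{majorant}, $h_j^R-\sigma_j$ is harmonic and bounded by $C(\eta)$ on a ball of radius $c(\eta)R$ about it. So its gradient there is $o(1)$. The forms $\partial\sigma_j-\partial s_j$ and $\sum\partial\sigma_j$ are also $o(1)$ there. Thus the left side of the desired inequality is within $C\eta+o(1)$ of $\|(b,b')\|^2$ at this point.

The left side is bounded, and is subharmonic by (R5). On a ball of radius $\delta R$, the function $\|(b,b')\|^2$ oscillates by $O(\delta)$. Apply (R3) on such balls, and let first $t$, then $\eta$, and then $\delta$ tend to zero.
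\end{proof}

Call a radius \emph{dyadic} if it has the form $2^{-i}R$.

\begin{prop}\label{dyadic}
There is a dyadic $r_*$ with $1\le r_*\le C$ such that $\cM(r)\ge cr$ for $r_*\le r\le R$. For dyadic $r\ge8r_*$,
\begin{equation}\label{step}
0\le h_j^r-h_j^{r/2}\le C,\qquad|\nabla(h^r_j-h_j^{r/2})|\le C/r\qquad\text{on }B(r/4).
\end{equation}
\end{prop}

\begin{proof}
We first show that $\cM(r/8)\ge c_1r/8$ implies \eqref{step}, with a constant $C(c_1)$. The function $h_j^r-h_j^{r/2}$ is nonnegative and harmonic on $B(r/2)$, and is at most $h_j^r-\sigma_j$. Since $\cM(r)\le\cM(r/8)+Cr$, inequality \eqref{majorant} bounds it by $C(c_1)$ at some point of $B(r/4)$. Now apply (R2).

It remains to prove $\cM(r)\ge c_1r$ for dyadic $r\ge r_*$. This is clear if $f=1$, so let $f=w_1$. We use downward induction, with $c_1$ to be chosen. Lemma \ref{top} covers $r\ge R/64$ when $c_1$ is small.

Suppose $r\le R/128$ and the claim holds for all larger dyadic radii. Summing \eqref{step} over the radii from $16r$ to $R$ gives
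\[
|\nabla(h_j^R-h_j^{8r})|\le C(c_1)/r\qquad\text{on }B(4r).
\]
Lemma \ref{thin}, applied on $B(2r)$, gives $p'\in B(r/2)$ with $|\hat f(p')|\ge c(c_1)r$. By \eqref{majorant}, $h_j^{8r}-\sigma_j$ is harmonic and bounded by $C(c_1)$ on a ball of radius $c(c_1)r$ about $p'$. Altogether,
\[
|\nabla(\sigma_j-h_j^R)|(p')\le C(c_1)/r .
\]
This is at most $1$ if $r\ge r_*(c_1)$. In that case Lemma \ref{top} bounds every $|d\log z_j|(p')$ by a constant \emph{independent of $c_1$}.

By \eqref{pinch}, it follows that $|d\hat w_1|(p')\ge c_0$, with $c_0$ independent of $c_1$. On the other hand, (R2) on $B(p',r/2)$ gives $|d\hat w_1|(p')\le C_n\cM(r)/r$. Choosing $c_1\le c_0/C_n$, and then $r_*$, closes the induction.
\end{proof}

Summing \eqref{step}, we obtain for dyadic $r\ge4r_*$
\begin{equation}\label{sum}
|\nabla(h_j^R-h_j^r)|\le C/r\ \text{ on }B(r/2),\qquad 0\le h_j^r(p)-h_j^{4r_*}(p)\le C\log r .
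\end{equation}

\subsection{Uniform charts}

\begin{prop}\label{charts}
Suppose $f=w_1$ and $|\hat f(p)|\le C_0$. There are constant positive multiples $\hat z_j$ of the $z_j$ with $|\hat z_0\cdots\hat z_m|=|\hat w_1|$ such that
\[
\log|\hat z_j|\le C(1+r)\qquad\text{on }B(r),\quad r\le R/8 .
\]
For each fixed $r$, the metric $\hat\omega$ is uniformly equivalent on $B(r)$ to the Euclidean metric in the coordinates $(\hat z_0,\dots,\hat z_m,\hat w_2,\dots,\hat w_{n-m})$. The constants may depend on $C_0$.
\end{prop}

\begin{proof}
Put $\bar h_j=h_j^{4r_*}(p)$. The function $\log|t\epsilon\cM(4r_*)|^2-\sum h_j^{4r_*}$ is nonnegative and harmonic on $B(4r_*)$. It is bounded at some point of $B(r_*)$, since $c\le\cM(r_*)\le\cM(4r_*)\le C$. By (R2), $\sum\bar h_j=\log|t\epsilon|^2+O(1)$.

So we may take $\hat z_j=e^{-\bar h_j/2}z_j$, after changing $\hat z_0$ by a bounded factor. The growth bound follows from $\sigma_j\le h_j^r$, Lemma \ref{top} and \eqref{sum}.

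By (R2), all $n$ coordinates have bounded gradient on $B(r)$. The wedge product of their differentials has the same norm as the form in \eqref{pinch}. This gives the two-sided bound.
\end{proof}

In particular, the image of $B(1)$ in these coordinates contains a Euclidean ball of definite radius about the image of $p$.

\subsection{Proof of Theorem \ref{thmA}}

\emph{Item 2.} Let $\hat\omega_\nu$ be $T$ times the $(1,1)$-form in brackets in \eqref{volform}, taken at $y_*$. Suppose $\hat\varrho_\nu(p)\ge8r_*$, and let $r\le R$ be the largest dyadic radius with $r\le\hat\varrho_\nu(p)$. For $j\ne\nu$, the function $\sigma_j$ is harmonic on $B(r)$, so $h_j^r=\sigma_j$.

By \eqref{sum} and Lemma \ref{top}, at $p$ we have
\[
\Big|\sum_{j\ne\nu}b_j\,d\log z_j+\sum b'_l\,d\hat w_l\Big|^2\le\big(1+o(1)+C/\hat\varrho_\nu\big)\,\|(b,b')\|^2\qquad(b_\nu=0).
\]
Here $\|(b,b')\|$ is exactly the $\hat\omega_\nu$-norm of this form. So $\hat\omega_\nu\le(1+o(1)+C/\hat\varrho_\nu)\hat\omega$. The volume forms agree up to a factor $1+o(1)$, and therefore
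\begin{equation}\label{close}
|\hat\omega-\hat\omega_\nu|\le o(1)+C/\hat\varrho_\nu .
\end{equation}
Finally, $|\partial s_j-d\log z_j|\le C\epsilon$, and the $dz_j$ are exponentially small by (R2). So $|\hat\omega_\nu-T\omega_{y,\nu}|=o(1)$.

\emph{Item 1.} Suppose $\hat\varrho_\nu(p)$ exceeds a large constant for some $\nu$. Then \eqref{close} holds on a ball of radius $r=\frac12\min(\hat\varrho_\nu(p),R)$. After unwrapping the torus, the coordinates $\hat w$ and $\log z_j$, $j\ne\nu$, give a Euclidean ball of radius $cr$ on which $\hat\omega$ is uniformly equivalent to the flat metric. The Calabi estimates give $|\mathrm{Rm}(\hat\omega)|\le Cr^{-2}$. A ball of definite radius in these coordinates is embedded, which bounds the injectivity radius from below.

Otherwise $p$ lies at bounded distance from some $D_j$. Then $f=w_1$ and $|\hat f(p)|\le C$, and we use Proposition \ref{charts} instead. In both cases all derivatives of the curvature of $\hat\omega$ are bounded.

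\emph{Item 3.} We return to the unscaled metric. Let $V$ be the real generator of the circle action defined by an integral $a\in\ft$, and put $v=V\varphi$. By (R2), $|\nabla\varphi|\le CT$. So $|v|\le CT$, and by Lemma \ref{glue} the functions $v$ of different charts agree up to an exponentially small error. We have
\[
\Box v=V\log|g|^2-\tr_\omega\mathcal L_V\omega_M .
\]
This is exponentially small, together with its derivatives, because the holomorphic functions $z_j$ are.

The function $v$ has mean zero on each orbit, and the orbits have length at most $C\epsilon$ by Proposition \ref{orbits}. So (R2) gives, for a large fixed $C_1$,
\[
|v(p')|\le\tfrac12\sup_{B(p',C_1\epsilon)}|v|+e^{-cT}.
\]
By Lemma \ref{lip}, this holds throughout $B(p,c/\epsilon)$, so we can iterate it $cT$ times. Hence $v$ is exponentially small. By the Schauder estimates, so is $\mathcal L_V\omega=\mathcal L_V\omega_M+\ddb v$. \qed

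\section{Taub-NUT type metrics}\label{secTN}

\subsection{Uniqueness}

\begin{thm}\label{thmU}
Two metrics $\omega,\omega'$ of Taub-NUT type on $\C^{k+1}$ with the same parameter $A$ differ by the action of an element of the complexified torus.
\end{thm}

\begin{proof}
Choose torus invariant potentials $\phi,\phi'$. Put
\[
\sigma=(\log|z_j|^2)_{j=1}^k,\qquad X=(\sigma,w)\in\R^k\times\C,\qquad \phi_A=\tfrac12A(\sigma,\sigma)+|w|^2 .
\]
Let $\cG=\{|w|\ge R_0\}$, with $R_0$ so large that both metrics are uniformly equivalent to $\omega_A$ there. We may assume that they have the same exponent $\gamma$.

\emph{Step 1: asymptotics.} This step applies to both metrics. On $\cG$, the $\sigma\sigma$, $\sigma w$ and $w\bar w$ derivatives of $\phi-\phi_A$ are $O(|w|^{-\gamma})$. Integrate along a path which goes radially out to $|w|=|X|$, crosses to $\sigma=0$ and $w>0$, and returns radially. This gives
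\begin{equation}\label{grad}
\partial_\sigma\phi=A\sigma+O(|X|^{1-\gamma})\qquad\text{on }\cG .
\end{equation}
On the line $\{z_1=\dots=z_k=1\}$, the Laplacian of $\phi-|w|^2$ is $O((1+|w|)^{-\gamma})$. After subtracting the real part of an entire function of $w$, we therefore have
\begin{equation}\label{pot}
\phi=\phi_A+O(|X|^{2-\gamma})\qquad\text{on }\cG .
\end{equation}

The functions $\partial_{\sigma_j}\phi$ are the moment maps, so they are globally Lipschitz. So is $w$, because $dw$ is the contraction of the parallel volume form with the torus generators, up to a constant. Thus, for $p,p'\in\cG$,
\begin{equation}\label{coarse}
|X(p)-X(p')|\le C\dist(p,p')+C(|X(p)|+|X(p')|)^{1-\gamma}.
\end{equation}
In particular $|X|$ is comparable to $1+\dist(0,\cdot)$ on $\cG$.

Let $D=\dist(p,\cG)$. Moving radially in $w$ shows that $\sup_{B(p,2D)}|w|\ge cD$. By Lemma \ref{thin}, $B(p,D/5)$ contains a point with $|w|\ge c'D$. That point is not in $\cG$, so $D\le C$. Hence Lemma \ref{thin} applies to $w$ on all sufficiently large balls, with uniform constants.

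\emph{Step 2: the complement of $\cG$.} For $a\in\R^k$, $b\in\C$ and $b_0\in\R$, put
\[
\psi=\phi'(\sigma+a,w)-\phi(\sigma,w)-\operatorname{Re}(bw)-b_0 .
\]
The translate $\omega_a'$ of $\omega'$ has the same volume form as $\omega$. By the AM-GM inequality, $\psi$ is subharmonic for $\omega$ and superharmonic for $\omega_a'$. Suppose $|a|,|b|\le Cr$ and $|b_0|\le Cr^2$, with $r$ large. We claim that, for the balls of $\omega$,
\begin{equation}\label{removal}
\sup_{B(0,r)}\psi\le\sup_{B(0,2r)\cap\cG}|\psi|+Ce^{-cr}.
\end{equation}

First we show that $\psi\le Cr^2$ on $B(0,2r)$. On $B(0,8r)$ we have $\log|z_j|\le Cr$. So any point of this ball outside $\cG$ lies in a polydisc whose radii $r_j$ satisfy $\prod r_j=R_0$ and $|\log r_j|\le Cr$. By \eqref{pot} and the maximum principle, both $\phi$ and $\phi'(\sigma+a,w)$ are at most $Cr^2$ on $B(0,8r)$. Since $\Box\phi$ is constant, (R4) and (R3) applied to $Cr^2-\phi$ give $\phi\ge-Cr^2$ on $B(0,2r)$. So $\psi\le Cr^2$ there.

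Let $v=(\psi-\sup_{B(0,2r)\cap\cG}|\psi|)_+$, which vanishes on $\cG\cap B(0,2r)$. By (R3) and Lemma \ref{thin}, for a large fixed $C_1$ we have $v(p)\le\frac12\sup_{B(p,C_1)}v$ whenever this ball lies in $B(0,2r)$. Iterating proves \eqref{removal}. The same estimate holds for $-\psi$ on the balls of $\omega'_a$.

\emph{Step 3: decay.} Define the nondecreasing function
\[
\cE(r)=\min_{a,b,b_0}\ \sup_{\cG\cap\{|X|\le r\}}|\psi| .
\]
By \eqref{pot}, $\cE(r)\le Cr^{2-\gamma}$. By \eqref{grad}, a minimiser satisfies $|a|\le Cr^{1-\gamma}$, and hence also $|b|\le Cr$ and $|b_0|\le Cr^2$. Put $\cE_r=\cE(r)+1/r$. We claim that, for some small $\vartheta>0$ and all large $r$,
\begin{equation}\label{decay}
\cE(\vartheta r)\le\vartheta^{2-\gamma/2}\,\cE_r .
\end{equation}

Take any sequence $r\to\infty$, with minimisers $\psi$, and consider $\psi(rX)/\cE_r$. These functions are bounded by $1$ on $\{|X|\le1,\ |w|\ge R_0/r\}$. They solve linear elliptic equations whose coefficients converge, locally uniformly on $\{w\ne0\}$, to those of the Laplacian of $\omega_A$. By the Krylov-Safonov estimate, a subsequence converges locally uniformly on $\{|X|<1,\ w\ne0\}$ to a harmonic function $\psi_\infty$. As $|\psi_\infty|\le1$, it extends harmonically across $\{w=0\}$.

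The convergence is in fact uniform on the rescaling of $\cG\cap\{|X|\le c_0r\}$, for a small constant $c_0$. To see this, take $p$ in this set and small $\delta,\eta>0$. By \eqref{removal}, $\psi/\cE_r\le1+o(1)$ on $B(p,\delta r)$. By \eqref{coarse}, on the part of this ball where $|w|\ge\eta\delta r$ we have
\[
\psi/\cE_r\le\psi_\infty(X(p)/r)+C\delta+o(1).
\]
The rest of the ball is a fraction at most $C/|\log\eta|$. So (R3) gives
\[
\psi(p)/\cE_r\le\psi_\infty(X(p)/r)+C\delta+C/|\log\eta|+o(1).
\]
The lower bound follows in the same way, using $\omega_a'$.

On $\{|X|\le\vartheta\}$, the function $\psi_\infty$ is affine up to $O(\vartheta^2)$. We remove the constant and the $w$-linear part by changing $b_0$ and $b$. We remove the $\sigma$-linear part by changing $a$ by $O(\cE_r/r)$; by \eqref{grad}, this introduces an error $O(r^{-\gamma}\cE_r)$. Hence $\cE(\vartheta r)\le(C\vartheta^2+o(1))\cE_r$, which proves \eqref{decay}.

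\emph{Step 4.} Iterating \eqref{decay} from the scale $\vartheta^{-i}r$ gives
\[
\cE(r)\le\vartheta^{i(2-\gamma/2)}\cE(\vartheta^{-i}r)+C/r .
\]
The first term tends to zero as $i\to\infty$, since $\cE(r)\le Cr^{2-\gamma}$. So $\cE(r)\le C/r$, and monotonicity forces $\cE\equiv0$. Thus $\omega=\omega_a'$ on an open set for some $a$, and hence everywhere by real analyticity.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

Item 1 follows from \eqref{close} and the Calabi estimates, in the coordinates $\hat w-\hat w(p_t)$ and $z_j/z_j(p_t)$, $j\ne\nu$.

Suppose now that $\varrho(p_t)/\epsilon$ is bounded. Pass to a subsequence along which $p_t$ converges to a point of $S$, and each $\dist(p_t,D_j)/\epsilon$ is either bounded or tends to infinity. Let $I$ be the set of indices for which it is bounded. Then $|I|\ge2$. At a point of $D_j$ we have $x_j=\infty$, so Lemmas \ref{Lambda} and \ref{lip} give $I\subset I(y)$. Relabel so that $0\in I$, and write $A=A_y$.

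\emph{Step 1: the limit as a domain.} Make a linear change of the coordinates $w$, altering $w_1$ only by a constant factor, so that $\ell(y)\omega_E$ is standard at the limit point. Translate $\hat w_2,\dots,\hat w_{n-m}$ to vanish at $p_t$, and rescale $\hat z_0$ so that $\prod\hat z_j=\hat w_1$.

By Theorem \ref{thmA} and Proposition \ref{charts}, a subsequence converges smoothly to a complete Ricci-flat K\"ahler manifold $(Z,\omega_\infty)$. The coordinates converge to an open embedding of $Z$ into $\C^{m+1}\times\C^{n-m-1}$. We denote the limiting coordinates by $(z,w')$, and put $w=z_0\cdots z_m$. By Hurwitz's theorem, $z_j$ has a zero on $Z$ exactly when $j\in I$. So $Z\subset Z_I$.

Put $\omega^\flat=\omega_A+\omega_{\mathrm{Eucl}}$ on $\{w\ne0\}$. The limit has the following properties.
\begin{enumerate}
\item[(a)] $\omega_\infty^n=(\omega^\flat)^n$, and $|\omega_\infty-\omega^\flat|\le C/|w|$ for large $|w|$. This follows from \eqref{volform} and \eqref{close}, since $\hat\varrho_0\ge c\min(|\hat f|,R)$.

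\item[(b)] Every point with $|w|\le C_0$ has a \emph{standard chart}. This is a Euclidean ball of radius $c(C_0)$ about the point, contained in $Z$, in coordinates $(\lambda_jz_j,w')$ with $\lambda_j>0$ and $\prod\lambda_j=1$. On it the $\lambda_jz_j$ are bounded, and $\omega_\infty$ is uniformly equivalent to the Euclidean metric. This follows from Proposition \ref{charts}.

\item[(c)] The fields $\xi_a$ and $\partial/\partial w'_l$ are bounded, by (a) and (b). They are therefore complete, so $Z$ is invariant under $(\C^*)^m\times\C^{n-m-1}$. The metric is torus invariant by Theorem \ref{thmA}.

\item[(d)] $\log|z_j|\le C(1+r)$ and $\sup|w|\ge cr$ on large balls of radius $r$ about the base point, and $|\nabla w|\le C$. For $j\notin I$, the form $d\log z_j$ is bounded, by Lemma \ref{top} and \eqref{sum}.
\end{enumerate}

\emph{Step 2: $Z=Z_I$.} By (b), the set $w(Z)\setminus\{0\}$ is open and closed in $\C^*$. So $Z\supset\{w\ne0\}$ by invariance. For $j\in I$, openness and invariance show that $Z$ contains the open orbit in $\{z_j=0\}$. Hence $Z_I\setminus Z$ lies in the codimension two set $\Sigma$ where two of the $z_j$ vanish.

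By Harvey's theorem \cite{Harvey}, $\omega_\infty$ extends across $\Sigma$ as a closed positive current. It therefore has local plurisubharmonic potentials on $Z_I$, smooth away from $\Sigma$. Consider the disc
\[
z_0=0,\qquad z_j=\zeta\ \ (j\in I\setminus\{0\}),\qquad z_j=1\ \ (j\notin I),\qquad w'=0 .
\]
It meets $\Sigma$ only at $\zeta=0$. A potential restricts to a subharmonic function on it which is not identically $-\infty$. So the punctured disc has finite area near $\zeta=0$.

The field $\zeta\partial_\zeta$ is the restriction of $\xi_a$ with $a=\sum_{j\in I}(e_j-e_0)$. Finite area implies that $|\xi_a|$ is arbitrarily small at some points of the punctured disc. In the standard chart at such a point, all the $\lambda_jz_j$ with $j\in I$ are small. So this chart contains a point with $z_j=0$ for all $j\in I$. Every orbit in $Z_I\cap\{w=0\}$ has that point in its closure. By openness and invariance, $Z=Z_I$.

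\emph{Step 3: splitting.} Let $\alpha$ be one of the forms $d\log z_j$, $j\notin I$, or $dw'_l$. Let $\eta$ be its $\omega^\flat$-dual vector field. This is $\xi_a$ with $a\perp_A\ft_I$ in the first case, and $\partial/\partial w_l'$ in the second. Both $|\alpha|^2$ and $|\eta|^2$ are bounded and subharmonic. By (a), they tend to their constant $\omega^\flat$-values as $|w|\to\infty$.

By (d) and Lemma \ref{thin}, each set $\{|w|\le C\}$ has density zero in large balls. So (R3) gives $|\alpha|\le|\alpha|_{\omega^\flat}$ and $|\eta|\le|\eta|_{\omega^\flat}$ everywhere. But $\alpha(\eta)=|\alpha|_{\omega^\flat}|\eta|_{\omega^\flat}$, so equality holds in both. By (R5), $\alpha$ and $\eta$ are parallel. They are also $\omega_\infty$-dual to each other, by the equality case of Cauchy-Schwarz.

Thus the fields $\xi_{a^j}$, $j\notin I$, and $\partial/\partial w'_l$ are parallel, and have the same inner products as for $\omega^\flat$. They are orthogonal to
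\[
N=\{z_j=1\ (j\notin I),\ w'=0\}\cong\C^I .
\]
Flowing $N$ along them gives formula \eqref{twisted}, with $\omega_\infty|_N$ in place of $\omega^{TN}$. By (a), (c) and (d), the metric $\omega_\infty|_N$ is of Taub-NUT type with parameter $A|_{\ft_I}$. Theorem \ref{thmU} identifies it. It is not flat, since it has a nonzero bounded Killing field with a zero, and Euclidean space has none. This proves item 2.

For item 3, take a chart with $f=w_1$ around the given point of $S$. Choose $p_t$ to have the same $w$-coordinates as that point, with $z_j=0$ for $j\in I(y)$ and $x_j=y_j$ for $j\notin I(y)$. Then $p_t\in X_t$, and $\Lambda(p_t)=y$ by Lemma \ref{Lambda}. Since $p_t\in D_j$ for all $j\in I(y)$, item 2 gives $I=I(y)$. \qed

\section{Further discussions}\label{secFurther}

\subsection{Comparison with gluing}

For $m=1$, Sun-Zhang \cite{SZ} obtain more than we do in two respects. They describe the ends of the interval, and they identify the correction of order $\epsilon$ along the neck in terms of a Green's current. Theorem \ref{thmA} shows that the neck is torus invariant up to $O(|t|^c)$ for every $m$, but we have not computed this correction. It would be interesting to have a rate for the $o(1)$ term in Theorem \ref{thmA}, especially at the junctions of walls.

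\subsection{The model metrics}

Ma \cite{Ma} has constructed Taub-NUT type metrics on $\C^{k+1}$ by extending the method of \cite{LiTaub}. We expect them to satisfy Definition \ref{defTN}, but have not checked this. Theorem \ref{thmU} would then identify them with the bubbles for $k\ge3$. Our proof produces the bubbles independently, for those parameters which occur in a degeneration.

\subsection{The boundary of the skeleton}

Our constants degenerate near $\partial\Delta$, where $\ell\to0$ and $E$ shrinks. The expected models there are generalised Tian-Yau metrics \cite[section 7.2.2]{Li}; see \cite{CL,LL} for constructions of such metrics. A description of $\omega_t$ on all of $X_t$ for $m\ge2$ would need precise boundary asymptotics for $u$, in the spirit of \cite{CT}. It would also need models for the places where the walls reach $\partial\Delta$.

\end{document}
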